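# Symplectic realization of cohomologically symplectic classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed $2n$-manifold, $n\ge2$, and let $a\in H^2(M;\mathbb R)$ satisfy $a^n\ne0$. We construct a closed symplectic manifold $(X,\omega)$ and a map $f:X\to M$ of nonzero degree such that $[\omega]=f^*a$ and $f$ is an isomorphism on fundamental groups. The degree is bounded in terms of $n$. It is one if $n=2$, if $n=3$ and $M$ is almost complex, or if $M$ is stably parallelizable. The construction works for homology classes of arbitrary finite complexes. It follows that, for $n\geq 2$, a finitely presented group is the fundamental group of a closed symplectically aspherical $2n$-manifold if and only if it has a real cohomology class of degree two with nonzero $n$-th power.

## 1. Introduction

A closed $2n$-manifold is *cohomologically symplectic* (c-symplectic) if it has a real cohomology class $a$ of degree two with $a^n\neq0$. Kasuya [K] proved that c-symplectic solvmanifolds are symplectic. More generally, he showed that a torsion-free virtually polycyclic group of rank $2n$ with such a class is the fundamental group of a closed aspherical symplectic manifold. Two general problems lie behind this result.

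1. *How far is a c-symplectic manifold from being symplectic?* A folklore conjecture [E2, Conjecture 6.1] says that almost complex c-symplectic manifolds of dimension at least six are symplectic. In dimension four this is false [Ta].
2. *Which groups are fundamental groups of closed symplectically aspherical manifolds*, that is, of those on which $[\omega]$ vanishes on $\pi_2$? See [IKRT] and [KRT1, Question 6.1].

The best general results I know are the following.

- Gompf [G] realized every finitely presented group as the fundamental group of a closed symplectic 4-manifold. His theorem does not prescribe the symplectic class or the fundamental class.
- Fine and Panov [FP] proved that every closed oriented even-dimensional manifold receives a map of positive degree from a symplectic manifold. Their theorem does not control the symplectic class, the degree, or the kernel on $\pi_1$.
- For the second problem, Kędra, Rudyak and Tralle recorded a necessary cohomological condition [KRT1, Proposition 6.2] and settled the abelian case [KRT2]. Further examples come from [IKRT] and [K]. See [DDJ] for recent work on the Kähler case.

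We solve the second problem completely, and the first up to a map of bounded degree that preserves $\pi_1$. Put $d_n=\prod_{i=1}^{2n-1}|\pi_i^s|$, where $\pi_i^s$ is the $i$-th stable homotopy group of spheres.

**Theorem A.** *Let $n\ge2$, let $K$ be a connected finite complex, and let $a\in H^2(K;\mathbb R)$ and $z\in H_{2n}(K;\mathbb Z)$ satisfy $\langle a^n,z\rangle>0$. Put $d=1$ in each of the following cases, and $d=d_n$ otherwise:*

- *$n=2$;*
- *$n=3$ and $z$ is represented by a closed stably almost complex manifold;*
- *$z$ is represented by a closed stably parallelizable manifold.*

*Then there are a closed connected symplectic $2n$-manifold $(X,\omega)$ and a map $f:X\to K$ such that*
$$[\omega]=f^*a,\qquad f_*[X]=dz,\qquad f_*:\pi_1X\xrightarrow{\ \cong\ }\pi_1K .$$
*In place of the last condition, one can require $X$ to be an iterated bundle of closed surfaces of positive genus, hence aspherical.*

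**Corollary B.** *Let $M$ be a closed connected oriented $2n$-manifold, $n\ge2$, and let $a\in H^2(M;\mathbb R)$.*

1. *We have $\langle a^n,[M]\rangle>0$ if and only if there are a closed symplectic $(X,\omega)$ and a map $f:X\to M$ of positive degree, bijective on $\pi_1$, with $[\omega]=f^*a$.*
2. *In that case $f$ can be chosen of degree one if $n=2$ or if $M$ is stably parallelizable. For $n=3$, it can be chosen of degree one if and only if $M$ is almost complex.*

**Corollary C.** *Let $\Gamma$ be finitely presented and $n\ge2$. Then $\Gamma$ is the fundamental group of a closed symplectically aspherical $2n$-manifold if and only if $a^n\ne0$ for some $a\in H^2(\Gamma;\mathbb R)$. Every such $a$ occurs as the class of the symplectic form.*

Thus the necessary condition in [KRT1] is sufficient. For example, $G*\mathbb Z^{2n}$ occurs in dimension $2n$ for every finitely presented $G$. Thompson's simple group $T$ occurs in every even dimension at least four, because its Euler class is not nilpotent [GhS].

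**Corollary D.** *Every closed connected oriented $2n$-manifold, $n\ge2$, receives a map of positive degree at most $d_n$ from a closed symplectic manifold, inducing an isomorphism on $\pi_1$. It also receives a map of positive degree at most $d_n$ from a closed aspherical symplectic manifold. For $n=2$ both degrees can be taken to be one.*

We do not prove the existence conjecture itself: our $X$ has much more homology than $M$. We also leave open whether degree one is possible for all almost complex $M$ when $n\ge4$.

**Method.** We sweep out $dz$ by a family of symplectic $2k$-manifolds, starting from a family of points and raising $k$ by one at a time. Each step has three ingredients.

- A theorem of Galatius and Randal-Williams lets us sweep out the parameter space by surfaces (§2).
- Over each surface lies a symplectic fibration. Thurston's construction [Th] would make it symplectic but change the cohomology class. We keep the class by adding genus to the surface (§3). Trading curvature for genus by means of commutators is a known idea; see [Ba], [KM] and [E1]. We prove a version with parameters and with control of supports.
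- A surgery removes the unwanted fundamental group (§4). It is in the spirit of Gompf's use of rational elliptic surfaces [G].

**Conventions.** Homology has integer coefficients. A *handle* is a 2-torus with an open disc removed. Bases of bundles may have boundary. For a bundle $p:E\to B$ with closed oriented fibres, $p^!$ is the map on homology taking a cycle to its preimage.

## 2. Families of surfaces

Let $MT=MTSO(2)$ be the Thom spectrum of minus the universal oriented plane bundle. For a space $Y$, the Thom class gives a homomorphism
$$\pi_{m-2}(MT\wedge Y_+)\to H_m(Y).$$
Call a class *good* if it lies in the image.

**Lemma 2.1.** *Let $Y$ be a connected complex.*

1. *Classes in the image of $\pi_m^s(Y)\to H_m(Y)$ are good. These are the classes represented by stably parallelizable manifolds.*
2. *For every $z\in H_{2n}(Y)$, the class $d_nz$ is good.*
3. *Every class of degree four is good. So is every class of degree six represented by a stably almost complex manifold.*

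*Proof.* For (1), use the bottom cell $S^{-2}\to MT$.

For (2), consider the Atiyah–Hirzebruch spectral sequence for stable homotopy. The differentials leaving $H_{2n}(Y)$ land in subquotients of $H_{2n-i-1}(Y;\pi_i^s)$ with $1\le i\le 2n-1$. So $d_nz$ survives.

For (3), recall that $\pi_{-1}MT=\Omega_1^{SO}=0$. Also $\pi_1MT=0$, since by [MW] it is the abelianization of the stable mapping class group, which is perfect. Hence the bottom cell $S^0\to\Sigma^2MT$ extends over the 4-skeleton $MU^{(4)}$. The spectrum $(MU/MU^{(4)})\wedge Y$ is 6-connected, so $\pi_m(MU^{(4)}\wedge Y)\to\pi_m(MU\wedge Y)$ is onto for $m\le6$. Thus classes of degree four or six represented by stably almost complex manifolds are good. Finally, every class of degree four is represented by a closed oriented 4-manifold, and these are all stably almost complex. ∎

Fix a connected pointed finite complex $Y$ and a closed oriented 1-manifold $P$. Fix a map $P\to Y$ sending a distinguished component $P_0$ to the base point. For a compact connected oriented surface $F$ with boundary $P$, consider the space of $\pi_1$-surjective extensions $F\to Y$. Let $\mathcal M(F)$ be its homotopy orbit space under $\mathrm{Diff}_\partial(F)$. It classifies $F$-bundles $q:S\to B$ with trivialized boundary, together with maps $g:S\to Y$ of this kind on each fibre.

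Adding a handle near $P_0$, mapped to the base point, defines a stabilization map on $\coprod_F\mathcal M(F)$. Let $\mathcal M_\infty$ be the homotopy colimit.

**Theorem 2.2** (Galatius–Randal-Williams). *If $\mathcal M_\infty\neq\emptyset$, the Pontryagin–Thom map $\mathcal M_\infty\to\Omega^\infty(MT\wedge Y_+)$ is acyclic: its homotopy fibres have the homology of a point.*

This is [GRW, Theorem 1.5] in dimension two, for the tangential structure $BSO(2)\times Y\to BO(2)$. That theorem includes dimension two and does not require $Y$ to be simply connected.

Close up the fibres of a family by a fixed surface mapping to $Y$. By the Pontryagin–Thom description of $q^!$, the composite
$$H_i(B)\to H_i(\Omega^\infty(MT\wedge Y_+))\to H_i(MT\wedge Y_+)\to H_{i+2}(Y)$$
is $g_*q^!$ for $i>0$. It does not depend on the closing surface, because two choices differ by a cycle whose map to $Y$ factors through a surface.

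**Proposition 2.3.** *Let $g_0:F_0\to Y$ be a $\pi_1$-surjective extension as above, constant near $P_0$. Let finitely many good classes $w$ in $Y$ be given, each of degree at least four. Then there are connected pointed finite complexes $B_0'\subset B'$ and a family $(q,g)$ over $B'$ with the following properties.*

1. *The fibre $F$ over the base point is $(F_0,g_0)$ with handles added near $P_0$, mapped to the base point.*
2. *The map $H_1(B_0')\to H_1(B')$ is zero.*
3. *Each $w$ equals $g_*q^!w'$ for a good class $w'$ in $B_0'$.*
4. *The kernel of $\pi_1F\to\pi_1Y$ is normally generated by the elements $x^{-1}\ell(x)$, with $x\in\pi_1F$ and $\ell\in\pi_1B_0'$. Here $\ell$ acts by monodromy and $F$ is based on $P_0$.*

*Proof.* Take the component of $\Omega^\infty(MT\wedge Y_+)$ determined by $F_0$. Since the classes $w$ are good, they come from a map into this component from a wedge of spheres of dimension at least two.

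Pull $\mathcal M_\infty$ back to the wedge. By Theorem 2.2, the pullback maps to the wedge by a homology equivalence. So it is connected, has $H_1=0$, and has the same stable homotopy groups as the wedge. Choose a connected finite complex $B_0'$ mapping to the pullback and carrying the stable classes of the spheres. Their Hurewicz images $w'$ are good and satisfy (3).

The map $B_0'\to\mathcal M_\infty$ is zero on $H_1$. By compactness it factors through some $\mathcal M(F_1)$, by a map that is zero on $H_1$ and lands in the component of a stabilization of $(F_0,g_0)$. Stabilize three more times to get $F$. Then $F$ contains a subsurface $G$ of genus three, with one boundary circle, on which the map $g$ to $Y$ is constant. Killing $\pi_1G$ in $\pi_1F$ gives $\pi_1F_1$. After adding an arc to $B_0'$, we may assume (1).

Let $\Pi=\pi_1(\mathcal M(F),g)$. Its image in the mapping class group consists of the classes preserving $g$ up to homotopy relative to $P$. Let $J\subset\pi_1F$ be normally generated by the elements $x^{-1}\ell(x)$ with $\ell\in[\Pi,\Pi]$. Then $J$ is $\Pi$-invariant and lies in $\ker g_*$. We claim that $J=\ker g_*$.

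The mapping class group of $G$ maps to $\Pi$ and is perfect [FM, §5.1]. So its Dehn twists lie in $[\Pi,\Pi]$. Twisting along the standard generators shows that $\pi_1G\subset J$.

Now let $x\in\ker(\pi_1F_1\to\pi_1Y)$. Regard $F$ as $F_1$ with three tubes attached, and slide one foot of the first tube around $x$. After the tubes are collapsed to arcs, this diffeomorphism is homotopic relative to $P$ to the map that inserts $x^{\pm1}$ into the first arc and is otherwise the identity. Since $g_*x=1$, the slide preserves $g$ up to homotopy. So it comes from an element $\ell_x\in\Pi$.

A loop $y\in\pi_1G$ passing once through the first tube lies in $J$, hence so does $\ell_x(y)$. The image of $\ell_x(y)$ in $\pi_1F_1$ is conjugate to $x^{\pm1}$. This proves the claim.

As $\pi_1Y$ is finitely presented, $\ker g_*$ is finitely normally generated. So finitely many $\ell\in[\Pi,\Pi]$ suffice. Wedge the corresponding loops onto $B_0'$, giving (4). Every generator of $\pi_1B_0'$ now maps into $[\Pi,\Pi]$, so it bounds an oriented surface in $\mathcal M(F)$. Attach these surfaces to obtain $B'$, giving (2). ∎

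By passing to regular neighbourhoods, we may take $B_0'\subset B'$ to be compact manifolds and the bundle to be smooth.

## 3. Trading curvature for genus

Let $Z\to\Sigma$ be a bundle over an oriented surface, with closed connected fibres of dimension $2k$. Let $\Omega$ be a closed 2-form on $Z$ whose restriction $\omega$ to each fibre is symplectic. A form on $Z$ is *horizontal* if its contraction with every vertical vector vanishes.

The *curvature* is the horizontal 2-form $R=R(\Omega)$ defined by
$$\Omega^{k+1}=(k+1)\,R\wedge\Omega^k .$$
It is the restriction of $\Omega$ to the $\Omega$-orthogonal complement of the fibres. If $R>0$, then $\Omega$ is symplectic. Let $\bar R\in\Omega^2(\Sigma)$ be the fibrewise mean of $R$ with respect to $\omega^k$. For closed $\Sigma$, the integral $\int_\Sigma\bar R$ is a positive multiple of $\int_Z\Omega^{k+1}$.

For a function $h$ on $Z$, write $dh=d^vh+\nabla h$ for the vertical and horizontal parts. For $k\ge1$ define the fibrewise Poisson bracket by
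$$\{h,h'\}\,\omega^k=-k\,d^vh\wedge d^vh'\wedge\omega^{k-1}.$$
Let $\vartheta=\sum h_i\xi_i$, where the $\xi_i$ are 1-forms on $\Sigma$. Then $\Omega+d\vartheta$ has the same restriction to the fibres as $\Omega$. Expanding its top power gives
$$R(\Omega+d\vartheta)=R(\Omega)+\sum_i(\nabla h_i\wedge\xi_i+h_i\,d\xi_i)+\sum_{i<j}\{h_i,h_j\}\,\xi_i\wedge\xi_j.\tag{3.1}$$

To *stabilize* a surface bundle $S\to B$, choose finitely many disjoint trivialized disc subbundles and replace each disc by a handle. In each new handle fix the complement of a boundary collar, and call it the *core*. There is a smooth fibrewise map $c:S^+\to S$ from the new bundle with these properties:

- it is the identity outside the new handles;
- it collapses each core to the centre of its disc;
- it is an orientation-preserving diffeomorphism from the complement of the cores to the complement of the centres.

We allow this operation to be repeated, provided later discs avoid earlier cores. On each fibre, $c$ has degree one, and on $\pi_1$ it is the quotient by the fundamental groups of the cores.

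**Proposition 3.1.** *Let $S\to B$ be a bundle of closed connected oriented surfaces over a compact manifold. Suppose it contains a trivial subbundle $B\times\Sigma^0$, where $\Sigma^0$ is a nonempty disjoint union of handles. Let $Z\to S$ be a bundle with closed connected fibres of dimension $2k\ge2$, and let $C_1,C_2\subset Z$ be disjoint closed sets.*

*Let $\Omega_b$, $b\in B$, be a smooth family of closed 2-forms on the $Z_b$, symplectic on the fibres of $Z_b\to S_b$. Assume that $\bar R>0$ everywhere and that $R>0$ over $B\times\Sigma^0$.*

*Then there are a stabilization $c:S^+\to S$ away from $B\times\Sigma^0$ and a smooth family of horizontal 1-forms $\vartheta_b$ on $c^*Z_b$, vanishing over $\Sigma^0$, such that:*

1. *$c^*\Omega_b+d\vartheta_b$ has positive curvature for all $b$;*
2. *for each core $H$ there is $j\in\{1,2\}$, independent of $b$, such that over $H$ the restriction of $\vartheta_b$ to $c^*C_j$ is pulled back from a 1-form on $H$.*

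*Proof.* Suppose that $R>0$ over a compact set $A\subset B$, possibly empty. Let $A'$ be a compact subset of a contractible open set $U\subset B$. We construct a stabilization and a perturbation satisfying (2), after which $R>0$ over $A\cup A'$ and the hypotheses hold with the new cores added to $\Sigma^0$.

Finitely many such steps prove the proposition. Property (2) persists, because later steps change nothing over earlier cores, and earlier horizontal forms pull back to zero over later cores.

*Step 1: the target curvature.* Let $\Sigma^1$ be the closure of the complement of $\Sigma^0$ in a fibre. It is connected and has nonempty boundary. The corresponding subbundle of $S$ has a trivial boundary collar. Trivialize this subbundle over $U$, compatibly with the collar. Choose an orientation-preserving immersion $x=(x_1,x_2):\Sigma^1\to\mathbb R^2$, and write
$$R=r\,dx_1\wedge dx_2,\qquad \bar R=\bar r\,dx_1\wedge dx_2 .$$

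Choose a compactly supported function $\chi:U\times\operatorname{int}\Sigma^1\to[0,1]$ that equals one at every point of $A'\times\Sigma^1$ above which $r$ is not everywhere positive. Put $u=\chi(\bar r-r)$. Then $u$ has mean zero on each fibre of $Z\to S$, and $r+u>0$ over $(A\cup A')\cap U$.

*Step 2: $u$ is a sum of brackets.* Fibrewise Hodge theory gives a smooth family of primitives of $u\omega^k$, vanishing on fibres where $u$ vanishes identically. Write these primitives as $-k\,\xi\wedge\omega^{k-1}$, with $\xi$ a fibrewise 1-form.

Use a partition of unity subordinate to small bundle charts, each missing $C_1$ or $C_2$. This gives $\xi=\sum_{i=1}^l\varphi_i\,d^v\psi_i$, where the $\psi_i$ are cut-off fibre coordinates. Thus
$$u=\sum_{i=1}^lu_i,\qquad u_i=\{\varphi_i,\psi_i\}.$$
All these functions are supported over a compact set $U_1\times L\subset U\times\operatorname{int}\Sigma^1$. For each $i$, there is a $j$ such that the supports of $\varphi_i$ and $\psi_i$ both miss $C_j$.

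*Step 3: a periodic model.* Stabilize $T=\mathbb R^2/\mathbb Z^2$ at disjoint discs $D_1,\dots,D_l$. This gives a surface $T^+$ with cores $H^1,\dots,H^l$. Let $\tau$ be the pullback to $T^+$ of the standard area form of $T$. It has integral one, is nonnegative, and vanishes exactly on the cores. Choose the following 1-forms on $T^+$.

- Closed forms $\beta_i,\gamma_i$, supported in $\operatorname{int}H^i$, with $\int\beta_i\wedge\gamma_i=1$.
- Forms $\nu_i$ with $d\nu_i=\tau-\beta_i\wedge\gamma_i$, vanishing on every core other than $H^i$. They exist because the right side vanishes on those cores and has integral zero, and the complement of those cores is connected.
- A form $\mu$, supported in the interiors of the new handles, with $d\mu>0$ on the cores.

Choose $\rho:B\to[0,1]$, supported in $U$ and equal to one on $U_1$. Let $r_0>0$ be a lower bound for $\bar r$ over $\operatorname{supp}\rho$, and for $r+u$ over $(A\cup A')\cap\operatorname{supp}\rho$. Since $\tau>0$ on the compact set where $d\mu\le0$, there is $\delta>0$ such that
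$$r_0\tau+s\,d\mu>0\qquad\text{for }0<s\le2\delta.\tag{3.2}$$

*Step 4: the stabilization.* For small $\varepsilon>0$, consider the immersion $x_\varepsilon=x/\varepsilon \bmod \mathbb Z^2$ from $\Sigma^1$ to $T$. The components of $x_\varepsilon^{-1}(D_i)$ that meet $L$ are discs in $\operatorname{int}\Sigma^1$, mapped diffeomorphically to $D_i$.

These discs extend from $\operatorname{supp}\rho$ to disjoint trivialized disc subbundles over all of $B$. To see this, take the same number of parametrized discs in the trivial collar. An isotopy supported in $\operatorname{int}\Sigma^1$ carries them to the chosen discs. Run this isotopy for a time depending on $b$, equal to one on $\operatorname{supp}\rho$ and to zero outside a compact subset of $U$.

Stabilize along these subbundles, using the model of Step 3. The form $\mu$ is then defined on each new handle over all of $B$; extend it by zero. Over $\operatorname{supp}\rho$, the map $x_\varepsilon$ lifts to an immersion into $T^+$ near $c^{-1}(L)$ and near the new handles. Use it to pull back $\beta_i,\gamma_i,\nu_i$ and a fixed metric on $T^+$. Write $\tau$ for $\varepsilon^{-2}c^*(dx_1\wedge dx_2)$, which agrees with the model form there.

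*Step 5: the perturbation.* Suppress pullbacks of functions by $c$. For $0<t\le\delta\varepsilon^2$, put
$$\vartheta=\sum_i\big(\varepsilon\varphi_i\beta_i+\varepsilon\psi_i\gamma_i+\varepsilon^2u_i\nu_i\big)+(\delta\varepsilon^2\rho+t)\,\mu .$$
Property (2) follows from the support conditions in Steps 2 and 3.

Apply (3.1) over $\operatorname{supp}\rho$. Horizontal differentiation commutes with pullback by $c$, and $dc=O(\varepsilon)$ in the chosen metric. The terms are as follows.

- The terms $\nabla\varphi_i\wedge\beta_i$ and $\nabla\psi_i\wedge\gamma_i$ vanish, because $c$ is constant on the cores.
- The brackets among the terms of order $\varepsilon$ contribute $\varepsilon^2\sum u_i\,\beta_i\wedge\gamma_i$, because the cores are disjoint. Together with $\varepsilon^2\sum u_i\,d\nu_i$, this gives $\varepsilon^2u\tau$.
- The terms $\varepsilon^2\nabla u_i\wedge\nu_i$ and all other brackets are $O(\varepsilon^3)$.

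So the new curvature is
$$R^+=\varepsilon^2\big((r+u)\tau+s\,d\mu\big)+O(\varepsilon^3),\qquad s=\delta\rho+t/\varepsilon^2\in(0,2\delta].$$
Its fibrewise mean is given by the same formula with $\bar r$ in place of $r+u$.

The error is uniform and is supported over $U_1\times c^{-1}(L)$. There $s\in[\delta,2\delta]$, so (3.2) holds with a uniform positive lower bound. Fix $\varepsilon$ small. Then, over $\operatorname{supp}\rho$, we have $\bar R^+>0$ everywhere and $R^+>0$ over $A\cup A'$. Also $R^+>0$ over the cores, where $\tau=0$ and $d\mu>0$.

Over the closure of $B\setminus\operatorname{supp}\rho$ we have exactly $R^+=c^*R+t\,d\mu$. The map $c$ degenerates only on the cores, where $d\mu>0$. By compactness, the same three conclusions hold there for small $t$. This completes the step. ∎

## 4. A simply connected replacement for a product of handles

**Lemma 4.1.** *Let $H$ be a handle. There are 1-forms $\kappa_1,\kappa_2$ on $H$ with $d\kappa_i>0$, and a compact simply connected exact symplectic 4-manifold with corners $(Q,d\Lambda)$, such that $(Q,\Lambda)$ near its boundary is identified with $(H\times H,\kappa_1+\kappa_2)$ near its boundary.*

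*Proof.* Let $Y_0$ be a del Pezzo surface of degree one. Take two distinct smooth anticanonical curves $A_1,A_2$. They are tori of square one, meeting transversally in one point. Blow up points $p_1\in A_1\setminus A_2$ and $p_2\in A_2\setminus A_1$. In the resulting simply connected surface $Y$, the proper transforms satisfy $T_1^2=T_2^2=0$ and $T_1\cdot T_2=1$.

Suppose an irreducible curve in $Y$ misses $T_1\cup T_2$. Its image $C\subset Y_0$ is a curve meeting $A_1$ only at $p_1$. Since $A_1$ is ample, $\mathcal O(C)|_{A_1}\cong\mathcal O_{A_1}(mp_1)$ for some $m>0$. For each $m$ and each class in the countable group $\operatorname{Pic}Y_0$, only finitely many $p_1$ satisfy this. Choose $p_1$ outside the resulting countable set, so that no such curve exists. Then $T_1+T_2$ is ample by the Nakai–Moishezon criterion.

Take a Kähler form Poincaré dual to $T_1+T_2$. It gives each torus area one and is exact on the complement of $T_1\cup T_2$. The fundamental group of this complement is normally generated by the two meridians. Each meridian bounds a disc in one of the last two exceptional spheres. So the complement is simply connected.

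By [G, Lemma 2.3], a small isotopy through symplectic surfaces makes the two tori symplectically orthogonal. The neighbourhood theorem for such configurations [GS, §3] says that their neighbourhoods are determined by the intersection pattern, genera, squares and areas. Hence a neighbourhood of $T_1\cup T_2$ is symplectomorphic to a neighbourhood of $(T\times0)\cup(0\times T)$ in the standard product $T\times T$.

Let $D\subset T$ be a small open disc about $0$, and put $H=T\setminus D$. Let $Q\subset Y$ be the complement of the image of $(T\times D)\cup(D\times T)$. It is simply connected and exact.

Near the boundary, a primitive on $Q$ differs from a split primitive on $H\times H$ by a closed form. By the Künneth formula, $H^2(H\times H,\partial;\mathbb R)\to H^2(H\times H;\mathbb R)$ is injective. So every degree one class on the boundary extends over $H\times H$. Absorb this class into the split primitive, and remove the remaining exact form with a cut-off function. ∎

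**Lemma 4.2.** *Let $\kappa$ be a 1-form on a handle $H$ with $d\kappa>0$. Let $\eta_b$ be a compact smooth family of 1-forms on a handle $H'$ with $d\eta_b>0$. For all small $t>0$ there are smooth families of embeddings $e_b:H\to\operatorname{int}H'$ and of closed 1-forms $\zeta_b$, compactly supported in $\operatorname{int}H'$, such that each $e_b$ is a homotopy equivalence and*
$$e_b^*(\eta_b+\zeta_b)=t\kappa .$$

*Proof.* Identify $H$ with the complement of a collar in $H'$. For small $t$, extend $t\,d\kappa$ to a smooth family of area forms on $H'$ that agree with $d\eta_b$ near $\partial H'$ and have the same total area. Moser's argument gives $e_b$ with $e_b^*d\eta_b=t\,d\kappa$. The closed form $t\kappa-e_b^*\eta_b$ has zero period on $\partial H$. So its image on $e_b(H)$ extends, smoothly in $b$, to a compactly supported closed form $\zeta_b$. ∎

## 5. Proof of Theorem A

Replace $K$ by a homotopy equivalent compact manifold with boundary, and represent $a$ by a closed 2-form $\alpha$. The powers $a^m$ are nonzero for $m\le n$. By Lemma 2.1 we can fix good classes $z_m\in H_{2m}(K)$, for $1\le m\le n$, with
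$$\langle a^m,z_m\rangle>0,\qquad z_n=dz .$$

### 5.1. The inductive data

For $0\le k<n$, a *$k$-family* consists of:

- compact connected manifolds $B_0\subset B$, with a base point $b_0\in B_0$;
- a bundle $p:E\to B$ with closed connected fibre $N=E_{b_0}$ of dimension $2k$;
- a smooth map $f:E\to K$ and a 1-form $\theta$ on $E$ such that $f^*\alpha+d\theta$ is symplectic on the fibres.

We require the following.

**(F1)** For $k<m\le n$ there is a good class $w_m\in H_{2m-2k}(B_0)$ with $f_*p^!w_m=z_m$.

If $k\ge1$, we impose three more conditions.

**(F2)** The map $H_1(B_0)\to H_1(B)$ is zero.

**(F3)** $E$ contains disjoint trivial subbundles $C_j=B\times W\times H_j$, for $j=1,2$. Here $H_j$ is a handle and $W$ is closed and connected, of dimension $2k-2$. On $C_j$, the map $f$ factors through $W$, and $\theta$ is a sum of forms pulled back from $W$ and from $H_j$.

Base $N$ at a point of $W\times\partial H_1$. The constant section through this point defines a monodromy action of $\pi_1B$ on $\pi_1N$. Let $\Delta$ be the quotient of $\pi_1N$ by the normal closure of $\pi_1H_1$, $\pi_1H_2$ and all $x^{-1}\ell(x)$ with $\ell\in\pi_1B_0$. By (F3), $f_*$ factors through $\Delta$.

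**(F4)** The induced map $\Delta\to\pi_1K$ is an isomorphism.

Taking $E=B=B_0=K$, $f=\mathrm{id}$ and $\theta=0$ gives a 0-family.

### 5.2. The basic construction

Fix a $k$-family. Let $q:S\to B'$ be a bundle of closed connected oriented surfaces $\Sigma$ over a compact connected manifold. Suppose it contains a trivial subbundle $B'\times\Sigma^0$, where $\Sigma^0$ is a nonempty disjoint union of handles. Some of these handles may be designated *reserved*. If $k\ge1$, at least one must be unreserved.

Let $g:S\to B$ be a smooth map that has rank at most one on each $\{b\}\times\Sigma^0$ and is constant, equal to $b_0$, on the reserved handles. Assume that
$$\langle a^{k+1},\,f_*p^!g_*[\Sigma]\rangle>0.\tag{5.1}$$
Base $\Sigma$ at a point of $\partial\Sigma^0$, on a reserved handle if there is one. We assume that $g$ sends this point to $b_0$.

**Lemma 5.1.** *There are a bundle $p':E'\to B'$ with closed connected fibre $N'$ of dimension $2k+2$, a map $f':E'\to K$ and a 1-form $\theta'$, such that $f'^*\alpha+d\theta'$ is symplectic on the fibres and the following hold.*

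1. *$f'_*p'^!=f_*p^!g_*q^!$.*
2. *For the reserved handles $H$, the bundle $E'$ contains disjoint subbundles $B'\times N\times H$. On each, $f'$ is the pullback of $f|_N$, and $\theta'$ is a sum of forms pulled back from $N$ and from $H$.*
3. *If $k=0$, then $E'=S$ and $f'=f\circ g$.*
4. *If $k\ge1$, then $\pi_1N'$ is generated by the images of $\pi_1N$ and of a $\pi_1B'$-equivariant homomorphism $\pi_1\Sigma\to\pi_1N'$. Conjugation by $\pi_1\Sigma$ acts on the image of $\pi_1N$ by the monodromy of $g^*E$. The groups $\pi_1H_1$ and $\pi_1H_2$, and the fundamental groups of the unreserved handles, have trivial image.*

*Proof.* *Step 1: positive mean curvature.* Put $Z=g^*E$ and pull back $f$, $\theta$ and the $C_j$. Consider $\Omega=f^*\alpha+d\theta$ on each $Z_b\to S_b$. Its curvature vanishes over $\Sigma^0$, by the rank assumption. By (5.1), $\int_\Sigma\bar R>0$.

Choose a 1-form $\eta^0$ on $\Sigma^0$ with $d\eta^0>0$ and $\int d\eta^0<\int_\Sigma\bar R$. The complement of $\Sigma^0$ is connected, so for each $b$ the form $\eta^0$ extends to $\eta_b$ on $S_b$ with $\bar R+d\eta_b>0$. This condition is open and convex. A partition of unity on $B'$ therefore makes $\eta_b$ smooth in $b$.

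Add $\eta_b$ to $\theta$. Now $\bar R>0$ everywhere and $R>0$ over $\Sigma^0$. If $k=0$, the forms are already symplectic and Steps 2 and 3 are omitted.

*Step 2: positive curvature.* Apply Proposition 3.1. We obtain $Z^+=c^*Z\to S^+$ and 1-forms $\theta_b$ such that $f^*\alpha+d\theta_b$ is symplectic on every $Z_b^+$.

*Step 3: surgery.* Consider the following pairs $(H_j,H')$:

- $H'$ is an unreserved handle of $\Sigma^0$, and $j$ is either 1 or 2;
- $H'$ is a core, and $j$ is the index given by Proposition 3.1(2).

These pairs give disjoint subbundles $B'\times W\times H_j\times H'$ of $Z^+\to B'$. On each of them $f$ factors through $W$, and
$$\theta_b=\theta_W+\lambda_j+\eta'_b ,$$
with summands pulled back from $W$, $H_j$ and $H'$. The form $d\lambda_j$ is an area form, which we use to orient $H_j$. The form $d\eta'_b$ is the curvature, so it is positive.

Apply Lemma 4.2, with one small $t$, to each $\lambda_j$ with $\kappa=\kappa_1$ and to each family $\eta_b'$ with $\kappa=\kappa_2$. The correcting form on $H_j$ is independent of $b$; pull it back to all of $c^*C_j$ and extend by zero. The correcting form on $H'$ extends by zero to $S_b^+$ and pulls back to $Z^+_b$. Adding these closed forms to $\theta_b$ does not change the symplectic forms.

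Each of our subbundles now contains a smaller one, $B'\times W\times H\times H$, on which $\theta_b=\theta_W+t(\kappa_1+\kappa_2)$. Using Lemma 4.1, replace it by $B'\times W\times Q$ with the form $\theta_W+t\Lambda$. Extend the map to $K$ by projecting to $W$. This defines $E'$, $f'$ and fibrewise 1-forms giving symplectic structures.

*Verification.* Over the reserved handles, the fibrewise 1-forms are split and independent of $b$. Extend them to a 1-form $\theta'$ on $E'$ satisfying (2). Statement (3) is clear.

The map $c$ has fibrewise degree one. Each surgery changes the preimage of a cycle $w$ by $w\times[W]\times[Q\cup-(H\times H)]$. On this cycle the map to $K$ factors through $W$, which has smaller dimension. This proves (1).

For (4), the base point of $N$ gives a section of $Z^+\to S^+$. So $\pi_1Z_b^+$ is generated by $\pi_1N$ and $\pi_1S_b^+$, the latter acting by monodromy.

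The map $\pi_1\partial(H\times H)\to\pi_1(H\times H)$ is onto, and $\pi_1Q=1$. By van Kampen's theorem, $\pi_1N'$ is the quotient of $\pi_1Z_b^+$ by the groups $\pi_1(H_j\times H')$. This identification is $\pi_1B'$-equivariant, since it is obtained by mapping both bundles to the bundle in which each replaced piece is collapsed onto $W$.

Over a core, $Z_b^+$ is a product, so the lifts of its loops through $C_1$ and through $C_2$ are freely homotopic. Hence the fundamental groups of all the cores die, and $\pi_1S_b^+\to\pi_1N'$ factors through $\pi_1\Sigma$. The pairs with $H'$ unreserved kill the remaining groups listed in (4). ∎

### 5.3. From a $k$-family to a $(k+1)$-family

Let $k\le n-2$. Let $V_0$ be a surface of genus two with one boundary circle $P_0$, mapped to $b_0$. Two disjoint handles in its interior will be the reserved handles. If $k=0$, put $V=V_0$.

If $k\ge1$, choose a nonempty finite set of loops generating $\pi_1B_0$. By (F2), each bounds a map to $B$ from a connected oriented surface of positive genus with one boundary circle. Let $V$ be the disjoint union of $V_0$, these surfaces, and copies of them with the opposite orientation.

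In both cases, let $\Sigma^0\subset\operatorname{int}V$ be a disjoint union of handles with planar complement, including the reserved ones. Precompose $V\to B$ with a smooth self-map of $V$, homotopic to the identity relative to the boundary, that squeezes each handle onto a graph. Then the map has rank at most one on $\Sigma^0$.

The 1-manifold $P=-\partial V$ is null-homologous in $B_0$. So it bounds a connected surface $F_0\to B_0$, which we take to be constant near $P_0$. By adding handles, we make this map onto on $\pi_1$. Taking the connected sum with a surface representing $w_{k+1}$ increases the left side of (5.1), for $F_0\cup V$, by $\langle a^{k+1},z_{k+1}\rangle>0$. So we may assume that (5.1) holds.

Apply Proposition 2.3 with $Y=B_0$ and the classes $w_m$ for $k+2\le m\le n$. Glue $B'\times V$ to the resulting family. We get a bundle $S\to B'$ with fibre $\Sigma=F\cup V$ and a map $g:S\to B$. After smoothing, these satisfy the assumptions of §5.2. Apply Lemma 5.1.

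We claim that $E'\to B'$, with $B_0'\subset B'$, is a $(k+1)$-family. Condition (F1) follows from
$$f'_*p'^!w_m'=f_*p^!g_*q^!w'_m=f_*p^!w_m=z_m .$$
Condition (F2) is Proposition 2.3(2). Condition (F3) is Lemma 5.1(2), with $N$ as the new $W$.

For (F4), let $\Delta'$ be the quotient of $\pi_1N'$ defined in §5.1. Let $\Theta$ be the quotient of $\pi_1\Sigma$ by all the handles of $\Sigma^0$ and by the monodromy relations from $\pi_1B'_0$. Killing the handles gives $\pi_1F$ modulo its boundary loops. So, by Proposition 2.3(4), $\Theta$ is $\pi_1B_0$ modulo the loops of $P$.

If $k=0$, the only such loop is constant, and $\Delta'=\Theta=\pi_1K$.

If $k\ge1$, these loops generate $\pi_1B_0$, so $\Theta=1$. By Lemma 5.1(4), $\pi_1\Sigma$ then has trivial image in $\Delta'$, and $\pi_1N\to\Delta'$ is onto. This surjection kills $\pi_1H_1$ and $\pi_1H_2$. It also kills the monodromy relations from $\pi_1B_0$, because $\pi_1F\to\pi_1B_0$ is onto. So it induces a surjection $\Delta\to\Delta'$. The composite $\Delta\to\Delta'\to\pi_1K$ is an isomorphism, and hence so is $\Delta'\to\pi_1K$. This proves the claim.

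### 5.4. The last step

By induction there is an $(n-1)$-family. Represent $w_n\in H_2(B_0)$ by a closed connected surface $g:\Sigma\to B_0$ of positive genus, onto on $\pi_1$. Let $\Sigma^0\subset\Sigma$ be a disjoint union of handles with planar complement, none of them reserved. Homotope $g$ to a based map of rank at most one on $\Sigma^0$. Condition (5.1) holds because $\langle a^n,z_n\rangle>0$.

Apply Lemma 5.1 with $B'$ a point. This gives a closed connected manifold $X=N'$ with the symplectic form $\omega=f'^*\alpha+d\theta'$. It satisfies
$$[\omega]=f'^*a,\qquad f'_*[X]=f_*p^!w_n=dz .$$
The handles normally generate $\pi_1\Sigma$, so $\pi_1\Sigma$ dies in $\pi_1X$. As in §5.3, we get a surjection $\Delta\to\pi_1X$ whose composite with $f'_*$ is an isomorphism. Hence $f'_*:\pi_1X\to\pi_1K$ is an isomorphism.

For the aspherical version, drop (F4) and omit Step 3 of Lemma 5.1 throughout. Conclusions (1) and (2) of that lemma are unaffected. Each new fibre is then a bundle over a surface of positive genus, with the previous fibre as its fibre. This completes the proof of Theorem A. ∎

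## 6. Proofs of the corollaries

**Corollary B.** If $f$ exists, then $\deg f\cdot\langle a^n,[M]\rangle=\int_X\omega^n>0$. The converse, and the existence statements in (2), follow from Theorem A with $K=M$ and $z=[M]$.

It remains to show that, for $n=3$, a degree one map forces $M$ to be almost complex. Wu's formula shows that the Stiefel–Whitney class $w_2(M)$ is the Gysin image of $w_2(X)$. So it has an integral lift, namely the Gysin image of $c_1(X)$. A closed oriented 6-manifold with this property is almost complex [W]. ∎

**Corollary C.** A symplectic form is aspherical exactly when its class is pulled back from the classifying space of the fundamental group [KRT1, Proposition 2.2]. This gives necessity.

Conversely, suppose $a^n\ne0$, and choose $z\in H_{2n}(\Gamma)$ with $\langle a^n,z\rangle>0$. Take a model of $B\Gamma$ with finite 2-skeleton. Apply Theorem A to a finite subcomplex that contains the 2-skeleton and carries $z$. ∎

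**Corollary D.** The manifold $M\#(S^2)^n$ is c-symplectic. Its collapse map to $M$ has degree one and is an isomorphism on $\pi_1$. Apply both versions of Theorem A to it and compose with the collapse. ∎
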